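\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand\hra{\hookrightarrow}

\begin{document}
\title[A Stein surface containing all open Riemann surfaces]
{Proper holomorphic embeddings of all open Riemann surfaces into a Stein surface with the density property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32H02, 32Q40. Secondary 32E10, 32M17, 32Q56.}
\keywords{Riemann surface, proper embedding, density property, Danielewski surface, Forster's conjecture}

\begin{abstract}
We prove that every open Riemann surface, with its given complex structure, embeds properly holomorphically into the Stein surface $xy=\sigma(z)$ in $\C^3$, where $\sigma$ is a Weierstrass sigma function. The same holds for $xy=p(z)$ with a generic entire function $p$, and the embeddings satisfy Runge approximation and interpolation on discrete sets. These surfaces have the density property. They are the first targets for which the statement of the Forster--Bell--Narasimhan conjecture is known to hold.
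\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
A Stein manifold has Varolin's {\em density property} \cite{V2001} if Lie combinations of complete holomorphic vector fields approximate every holomorphic vector field on it, uniformly on compacts. Besides $\C^2$, the basic examples in dimension two are the {\em Danielewski surfaces}
\begin{equation}
\label{eq:X}
  X=\{(x,y,z)\in\C^3\colon xy=p(z)\},
\end{equation}
where $p$ is an entire function whose zero set $P$ is nonempty and consists of simple zeros (Kaliman and Kutzschebauch \cite{KK}). The choice $p(z)=z$ gives $\C^2$.

We call $P$ {\em affinely dense} if, for every $k$, the tuples
\[
  (Aa_1+B,\ldots,Aa_k+B),\qquad A\in\C^*,\ B\in\C,\ a_1,\ldots,a_k\in P,
\]
are dense in $\C^k$. The lattice $\Z+i\Z$ is such a set; see Example \ref{ex}. Our main result is the following.

\begin{theorem}
\label{th:main}
Let $X$ be the Stein surface \eqref{eq:X}, with $P$ affinely dense. Then every open Riemann surface admits a proper holomorphic embedding into $X$.
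\end{theorem}

No restriction is placed on the genus, the ends or the conformal type. As far as we know, no Stein surface, with or without the density property, was previously known to contain all open Riemann surfaces as closed complex curves.

We obtain Theorem \ref{th:main} from a more precise statement, proved in \S\ref{sec:proof} by means of the lemmas in \S\ref{sec:mainlemma}. A compact subset of a complex manifold $S$ is {\em $\cO(S)$-convex} if it equals its hull with respect to the holomorphic functions on $S$.

\begin{theorem}
\label{th:main2}
Let $X$ be as in Theorem \ref{th:main}, and let $L\subset X$ be a compact $\cO(X)$-convex set. Let $S$ be an open Riemann surface, $K\subset S$ a compact $\cO(S)$-convex set, and $S'\subset S$ a closed discrete set. Suppose that a continuous map $f\colon S\to X$ satisfies the following conditions:
\begin{itemize}
\item[\rm (a)] $f$ is an injective holomorphic immersion on a neighborhood of $K$,
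\item[\rm (b)] $f|_{S'}$ is injective and proper, and
\item[\rm (c)] $f(S\setminus\mathring K)\cap L=\emptyset$.
\end{itemize}
Then for every $\epsilon>0$ there is a proper holomorphic embedding $F\colon S\hra X$, homotopic to $f$, such that
\[
  |F-f|<\epsilon\ \text{ on }K,\qquad F=f\ \text{ on }S',\qquad F(S\setminus\mathring K)\cap L=\emptyset .
\]
\end{theorem}

Any of the sets $K$, $S'$, $L$ may be empty. Injectivity cannot be dropped from (a), since a transverse double point of a curve in a surface survives small perturbations.

Andrist, Forstneri\v c, Ritter and Wold \cite{AFRW} proved the analogue of Theorem \ref{th:main2} for a Stein source of dimension $d$ and any Stein target with the density property of dimension at least $2d+1$. For Riemann surfaces the existence statement goes back to Andrist and Wold \cite{AW}. In dimension $2d$ one obtains proper immersions with double points \cite{AW,F2019}. It was asked in \cite{AFRW} whether such targets admit embeddings in the optimal dimension $[3d/2]+1$, which Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{S} reached for Euclidean targets when $d>1$. Theorem \ref{th:main2} attains this dimension, for the targets in Theorem \ref{th:main}, in the case $d=1$, where even the Euclidean problem is unsolved.

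That problem is the conjecture of Forster \cite{Fo} and of Bell and Narasimhan \cite{BN} that every open Riemann surface embeds properly into $\C^2$. Positive results cover finitely connected planar domains (Globevnik and Stens\o nes \cite{GS}, Wold \cite{W1}), circled domains with countably many boundary circles \cite{FW2013}, and interiors of compact bordered surfaces which are already embedded in $\C^2$ (Wold \cite{W2}, Forstneri\v c and Wold \cite{FW2009}). Alarc\'on and L\'opez \cite{AL} realized every topological type, but their method does not prescribe the complex structure. Ritter \cite{R} embedded certain planar domains into $\C\times\C^*$, with control of the homotopy class. Further references are in \cite{F2017,FK}. {\em We do not settle the conjecture for $\C^2$ itself}; see Remark \ref{rem:limits}.

When an embedded piece of $S$ is extended holomorphically to a larger piece, double points appear, and the difficulty is to remove them without changing the complex structure of $S$. We move them all to one line $H\subset X$ and blow up the points where the curve meets $H$. This is an affine modification in the sense of Kaliman and Zaidenberg \cite{KZ}, and in general it changes the target. Our main observation is that here the modified curve can be put back into the {\em same} surface $X$. An automorphism which is close to the identity on a large compact set can act on $H$ by any affine map. Affine density therefore lets us match the centers of the modification with zeros of $p$ that have not yet been used (Lemma \ref{lem:main}). To obtain properness we adapt Wold's method \cite{W1,W2} of pushing out boundary curves which pass through a pole. The same modification supplies the poles, so boundary points need not be exposed. We also use Kusakabe's theorem on Oka complements \cite{Ku}.

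\begin{example}
\label{ex}
Suppose that there are a constant $C$ and arbitrarily large discs all of whose points lie within distance $C$ of $P$. Then $P$ is affinely dense: dilate a given tuple by a large factor, translate it into such a disc, and replace its entries by nearby points of $P$. Theorems \ref{th:main} and \ref{th:main2} apply to the following surfaces.
\begin{itemize}
\item The surface $xy=\sigma(z)$, where $\sigma$ is the Weierstrass sigma function of any lattice.
\item The surface $xy=\sin(e^z)$. The zeros are $\log(\pi k)+\pi i m$ with $k\ge1$ and $m\in\Z$.
\item The surface $xy=p(z)$ for all $p$ in a residual subset of $\cO(\C)$. Indeed, having zeros that approximate an affine copy of a given tuple is an open condition, by Hurwitz's theorem. It is dense, since a polynomial can be multiplied by $\prod_j(1-z/a_j)$ with $(a_j)$ a distant translate of the tuple. Simplicity of all zeros is also a residual condition.
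\item All fibers over $t\ne0$ of the holomorphic family $xy=\sigma(tz)/t$. The fiber over $t=0$ is $\C^2$.
\end{itemize}
\end{example}

\section{The main lemma}
\label{sec:mainlemma}
Throughout, $X$ is as in Theorem \ref{th:main} and $S$ is an open Riemann surface. Distances in $X$ are measured in $\C^3$. A {\em domain} in $S$ will mean a compact, smoothly bounded, $\cO(S)$-convex set, possibly disconnected. Maps on a domain are understood to be holomorphic on a neighborhood of it, and so are approximations of such maps.

A map $g$ from a domain $N$ to $X$ is {\em generic} if it is an immersion whose only multiple points are finitely many transverse double points, with both preimages in $\mathring N$. We call these preimages a {\em double pair}, and their image a {\em double value}. By the transversality theorem for maps to Oka manifolds \cite[Chapter 8]{F2017}, every map $N\to X$ can be approximated by generic maps, whose double pairs may be taken to avoid a given smooth real curve. If $g$ is generic, then a map close to $g$ which still identifies each double pair of $g$ is generic and has no other double pairs.

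For $a\in P$ let $E_a$ be the line $\{x=0,\ z=a\}\subset X$. For a nonempty finite set $Q\subset P$ put
\[
  X_Q=X\setminus\bigcup_{a\in P\setminus Q}E_a,\qquad q(z)=\prod_{a\in Q}(z-a),\qquad w=w_Q=\frac{q(z)}{x}.
\]
The function $w$ is holomorphic on the open set $X_Q$, and $(x,w,z)$ maps $X_Q$ biholomorphically onto the algebraic surface $xw=q(z)$. The inverse is given by $y=w\,p(z)/q(z)$. Hence $X_Q$ is Stein and has the density property. The pair $(w,z)$ identifies $X_Q\cap\{w\neq0\}$ with $\C^*\times\C$. Every compact subset of $X$ lies in some $X_Q$, and if it is $\cO(X)$-convex then it is $\cO(X_Q)$-convex.

For entire functions $\alpha,\beta$ we have the {\em overshear} (cf.\ \cite{KL})
\begin{equation}
\label{eq:overshear}
  \Lambda_{\alpha,\beta}(x,w,z)=\Bigl(\frac{q(z')}{w},\,w,\,z'\Bigr),\qquad z'=ze^{w\alpha(w)}+w\beta(w).
\end{equation}
Since $z'-z$ is divisible by $w$, the first component $x+(q(z')-q(z))/w$ is holomorphic on $X_Q$. The inverse has the same form, so $\Lambda_{\alpha,\beta}$ is an automorphism of $X_Q$. It tends to the identity on compact subsets of $\{|w|\le r\}$ when $\alpha,\beta\to0$ uniformly on the disc $|w|\le r$.

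We use three known results. In each of them $Y$ stands for $X$ or $X_Q$, viewed as a closed surface in $\C^3$, and $W\subset Y$ is a compact $\cO(Y)$-convex (equivalently, polynomially convex) set. The complement $Y\setminus W$ is connected, because $Y$ is a connected Stein surface.

\begin{itemize}
\item[(A)] {\em Stolzenberg's theorem} \cite{St}. Let $\gamma\subset Y$ be a finite union of compact smooth curves. The part of the polynomial hull of $W\cup\gamma$ outside $W\cup\gamma$ is either empty or a one-dimensional analytic subset of $\C^3\setminus(W\cup\gamma)$. If $\gamma$ consists of disjoint arcs which miss $W$, then $W\cup\gamma$ is polynomially convex.
\item[(B)] {\em The Anders\'en--Lempert theorem} (\cite{FR}, \cite[Theorem 1.5]{FK}). Let $\Phi_t$, $t\in[0,1]$, be an isotopy of injective holomorphic maps from a neighborhood of $W$ to $Y$. If $\Phi_0$ is the identity and every $\Phi_t(W)$ is $\cO(Y)$-convex, then $\Phi_1$ is a uniform limit on $W$ of automorphisms of $Y$.
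\item[(C)] {\em Extension outside $W$.} Let $M\subset S$ be a domain and $g\colon M\to Y$ a holomorphic map with $g(bM)\cap W=\emptyset$. Then $g$ can be approximated on $M$ by holomorphic maps $S\to Y$ which send $S\setminus\mathring M$ into $Y\setminus W$ and take prescribed values in $Y\setminus W$ at finitely many points of $S\setminus M$.
\end{itemize}
To see (C), note that $S\setminus\mathring M$ retracts onto a graph containing $bM$, so a continuous extension with these properties exists. By Kusakabe \cite[Theorem 1.2]{Ku}, $Y\setminus W$ is an Oka manifold. The Oka principle in the form \cite[Theorem 1.3]{F2023} applies to continuous maps which are holomorphic near $M$ and send $S\setminus\mathring M$ into an Oka domain of the target. It yields holomorphic maps with the same property, with approximation on $M$ and interpolation on a subvariety.

The following consequences of (A) and (B) are standard.

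\begin{lemma}
\label{lem:move}
Let $Y$ and $W$ be as above, and let $e_1,\ldots,e_k$ be distinct points of $Y$.
\begin{itemize}
\item[\rm (i)] If $e'_j$ is close to $e_j$ for every $j$, there is an automorphism of $Y$ sending each $e_j'$ to $e_j$. It can be chosen to tend to the identity on compacts as $(e'_j)\to(e_j)$.
\item[\rm (ii)] If the $e_j$ lie outside $W$, they can be sent to any $k$ distinct points outside $W$ by an automorphism which is arbitrarily close to the identity on $W$.
\item[\rm (iii)] Let $\gamma$ be a finite union of disjoint compact smooth arcs which lie on an embedded complex curve and miss $W$. Then $\gamma$ can be sent outside any given compact set by an automorphism which is arbitrarily close to the identity on $W$.
\end{itemize}
\end{lemma}

\begin{proof}
By the density property, sums of complete vector fields are dense among all holomorphic vector fields \cite[\S1]{FK}. So the values of complete fields span $\bigoplus_jT_{e_j}Y$. Composing their flows and applying the inverse function theorem gives (i).

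The arcs in (iii) have disjoint neighborhoods in $Y\setminus W$ which are biholomorphic to bidiscs. Linear contractions of the bidiscs shrink the arcs into small coordinate balls. Such balls can be carried, by an isotopy of injective holomorphic maps, along any path in the connected configuration space of $Y\setminus W$. Extend the isotopy by the identity near $W$. By (A) the union of $W$ and the moving arcs stays $\cO(Y)$-convex, and (B) gives (iii). The same argument for points, followed by (i), gives (ii).
\end{proof}

Our modifications of a map $g$ will be large in general, but small near $W$ in the following sense. We say that $g'$ is {\em $\epsilon$-close to $g$ over $W$} if
\begin{equation}
\label{eq:close}
  |g'(s)-g(s)|<\epsilon\quad\text{whenever } g(s)\in W \text{ or } g'(s)\in W.
\end{equation}
Let $V$ be a compact neighborhood of $W$, and let $V_0\subset\mathring V$ be a smaller one. If $\Phi$ is an injective holomorphic map on an open set containing $V$ and is close to the identity on $V$, then $\Phi(V)\supset V_0$, and hence $\Phi^{-1}(V_0)\subset V$. It follows that \eqref{eq:close} holds when $g'$ is obtained from $g$ by a fixed finite number of compositions with such maps and uniformly small perturbations, provided that all errors are small enough.

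We now remove the double points. Part (b) of the lemma prepares the poles needed for properness.

\begin{lemma}
\label{lem:main}
Let $N\subset S$ be a domain, $g\colon N\to X$ a generic map, and $W\subset X$ a compact $\cO(X)$-convex set which contains no double value of $g$. Let $b_1,\ldots,b_m$ be distinct points of $N\setminus g^{-1}(W)$ which belong to no double pair. Given a compact set $L'\subset X$ and $\epsilon>0$, there are a holomorphic embedding $g'\colon N\hra X$ and a finite set $Q'\subset P$, with $W\cup L'\subset X_{Q'}$, such that
\begin{itemize}
\item[\rm (a)] $g'$ is $\epsilon$-close to $g$ over $W$, and
\item[\rm (b)] $g'(N\setminus\{b_1,\ldots,b_m\})\subset X_{Q'}$, and $w_{Q'}\circ g'$ has a simple pole at each $b_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a compact $\cO(X)$-convex neighborhood $V$ of $W$ which contains no double value and none of the points $g(b_i)$. Choose $Q$ such that $V\cup L'\cup g(N)\subset X_Q$, and write $w=w_Q$. We shall change $g$ by small perturbations and by injective maps close to the identity on $V$, keeping the name $g$ until the last step.

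{\em Step 1: a birational map.} For $c\in\C$ with $|c|>\max_V|w|$ and $c\ne0$, put
\[
  H=\{w=c\}\subset X_Q,\qquad u=1-w/c .
\]
The curve $H$ is a copy of $\C$ with coordinate $z$. In the original coordinates of $X$, define
\begin{equation}
\label{eq:Theta}
  \Theta\colon X_Q\setminus H\to X,\qquad \Theta(x,y,z)=(xu,\ y/u,\ z).
\end{equation}
Since $xu$ vanishes only where $x$ does, the image lies in $X_Q$.

The map $\Theta$ is injective. Indeed, $xu=x-q(z)/c$, so $\Theta(x,y,z)$ determines $x$ and $z$. If $x\ne0$, these determine $y$. If $x=0$, then $z=a\in Q$, and on $E_a$ the function $y/u$ is a nonzero multiple of $w/(1-w/c)$, which determines $w$. Being injective, $\Theta$ is biholomorphic onto its image. It tends to the identity on $V$ as $c\to\infty$. We fix a large $c$.

{\em Step 2: moving the double values to $H$.} Let $Z\subset N$ consist of the points $b_i$ and the points of all double pairs. The sets $g(Z)$ and $H$ lie outside $V$. By Lemma \ref{lem:move}(ii) we may compose $g$ with an automorphism of $X_Q$, close to the identity on $V$, and arrange that $g(Z)\subset H$.

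{\em Step 3: transversality.} Choose $h\in\cO(S)$ with simple zeros on $Z$ and no other zeros. Writing $g=(x,w,z)$, consider
\[
  g_t=(xe^{-th},\ we^{th},\ z)\colon N\to X_Q,\qquad t\in\C.
\]
These maps agree with $g$ on $Z$, so for small $t$ they are generic with the same double pairs. At a point of $Z$ we have $d(we^{th})=dw+ct\,dh$, which vanishes for only one value of $t$. Off $Z$, the equation $we^{th}=c$ reads $\log(c/w)/h=t$ for a local branch of the logarithm. It has a multiple root only if $t$ is a critical value of one of these local functions, and there are only countably many such values. Replacing $g$ by a suitable $g_t$ with $t$ small, we may thus assume that $g$ is transverse to $H$.

The set $Z'=N\cap g^{-1}(H)\supset Z$ is now finite. Let $z_1,\ldots,z_k$ be the distinct $z$-coordinates of the points of $g(Z')$. Each $z_j$ belongs either to one point of $Z'$ or to one double pair.

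{\em Step 4: matching with zeros of $p$.} Affine density remains true if only points of $P\setminus Q$ are allowed. To see this, replace each entry of a given tuple by $|Q|+1$ distinct nearby numbers and approximate the longer tuple. Hence there are arbitrarily small $\delta_1,\ldots,\delta_k\in\C$, distinct points $a_1,\ldots,a_k\in P\setminus Q$, and numbers $A\ne0$ and $B$ such that
\[
  A(z_j+\delta_j)+B=a_j,\qquad j=1,\ldots,k.
\]
Choose $\eta\in\cO(S)$ which equals $\delta_j/c$ at the points of $Z'$ belonging to $z_j$. We can take $\eta$ to depend linearly on $(\delta_j)$, so it is as small as we wish near $N$. Replace $g$ by the map $s\mapsto\Lambda_{0,\eta(s)}(g(s))$, where the number $\eta(s)$ is used as a constant function in \eqref{eq:overshear}. This leaves $w\circ g$ unchanged and replaces $z_j$ by $z_j+\delta_j$. It preserves the double pairs, since $\eta$ takes the same value at both points of each pair. The new map is therefore generic, with no further double pairs.

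Next pick $\alpha_0,\beta_0\in\C$ with $e^{c\alpha_0}=A$ and $c\beta_0=B$, and let
\[
  \alpha(w)=\alpha_0\,(w/c)^n,\qquad \beta(w)=\beta_0\,(w/c)^n .
\]
The automorphism $\Lambda_{\alpha,\beta}$ preserves $w$ and acts on $H$ by $z\mapsto Az+B$. Since $|w|<|c|$ on $V$, it is close to the identity on $V$ when $n$ is large. Composing $g$ with it, we reach the following situation: $g$ is generic and transverse to $H$, all its double values lie on $H$, and it meets $H$ exactly at the points with $z=a_1,\ldots,a_k$.

{\em Step 5: separating the branches.} Put $g'=\Theta\circ g$ on $N\setminus Z'$. There it is an injective immersion with values in $X_Q$.

Let $s\in Z'$ and $z(g(s))=a_j$. At $s$ the function $u\circ g$ has a simple zero, and $x\circ g$ takes the value $q(a_j)/c\ne0$. So the first component $xu$ of $g'$ has a simple zero at $s$. The second component is $p(z)/(xu)$, and $p(a_j)=0$. It follows that $g'$ extends to a holomorphic immersion at $s$, with
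\begin{equation}
\label{eq:slope}
  g'(s)=\Bigl(0,\ -\frac{c^2p'(a_j)}{q(a_j)}\cdot\frac{d(z\circ g)}{d(w\circ g)}(s),\ a_j\Bigr)\in E_{a_j}.
\end{equation}
The lines $E_{a_j}$ are pairwise disjoint and lie outside $X_Q$. Two points of $Z'$ go to the same line only if they form a double pair. In that case the two branches have different slopes in the coordinates $(w,z)$, and $p'(a_j)\neq0$, so \eqref{eq:slope} gives different values. Thus $g'$ is an embedding of $N$.

At points of $Z'$, the map is outside $V$ both before and after Step 5. So (a) follows from the discussion after \eqref{eq:close}. Finally, let $Q'$ consist of $Q$ and those $a_j$ which do not belong to any $b_i$. Then $g'$ leaves $X_{Q'}$ only at the points $b_i$. At each of them the numerator of $w_{Q'}\circ g'$ is nonzero and the denominator $x\circ g'$ has a simple zero. This proves (b).
\end{proof}

The next lemma transfers Wold's argument \cite{W1,W2} from $\C^2$ to $X_Q$.

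\begin{lemma}
\label{lem:push}
Let $N\subset S$ be a domain with a point $b_i$ chosen on each of its boundary curves $(i=1,\ldots,m)$. Let $g$ be a holomorphic embedding of a neighborhood of $N$ into $X$. Assume that $g$ takes values in $X_Q$ except at the points $b_i$, where $w_Q\circ g$ has simple poles. Let $W,L'\subset X_Q$ be compact, with $W$ $\cO(X)$-convex and $g(bN)\cap W=\emptyset$.

Then for every $\epsilon>0$ there are a domain $N'$, which differs from $N$ only in arbitrarily small neighborhoods of the points $b_i$, and a holomorphic embedding $g'\colon N'\hra X$ which is $\epsilon$-close to $g$ over $W$ and satisfies $g'(bN')\cap L'=\emptyset$.
\end{lemma}

\begin{proof}
Write $w=w_Q$. Choose a compact $\cO(X)$-convex neighborhood $V\subset X_Q$ of $W$ which misses $g(bN)$. Enlarging $L'$, we may assume that it contains $V$ and is $\cO(X_Q)$-convex.

The function $1/(w\circ g)$ is a local coordinate at each $b_i$. Deform $N$ slightly near $b_i$ so that $bN$ still passes through $b_i$ and is a straight segment in this coordinate. Choose the $m$ segments to have different directions. Let $\Gamma=g(bN\setminus\{b_1,\ldots,b_m\})$. For large $r$ we have $|w|<r$ on $L'$, and $\Gamma$ is the union of the following two parts:
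\begin{itemize}
\item the set $\Gamma_0=\Gamma\cap\{|w|\le r\}$, consisting of $m$ disjoint compact arcs;
\item $2m$ tails, which are graphs $z=z(w)$ over disjoint radial rays starting on the circle $|w|=r$.
\end{itemize}
By Lemma \ref{lem:move}(iii) there is an automorphism $\Psi$ of $X_Q$, close to the identity on $V$, with $\Psi(\Gamma_0)\cap L'=\emptyset$. The compact set $C=\Psi^{-1}(L')$ is $\cO(X_Q)$-convex and misses $\Gamma_0$. Choose $r'>r$ such that $|w|<r'$ and $|z|<r'$ on $C$.

Consider one tail, with initial point $(w_0,z_0)\in\Gamma_0$. The slice $\{z\colon(w_0,z)\in C\}$ is polynomially convex in $\C$, so its complement is connected. Join $z_0$ to a point of modulus greater than $r'$ by a path in this complement. The same path avoids the slices of $C$ over all $w$ near $w_0$. Traverse it over a short initial segment of the ray, and then stay at its endpoint. This gives a continuous function $\zeta(w)$ on the ray such that $\zeta(w_0)=z_0$ and $(w,\zeta(w))\notin C$.

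Define $\beta_0=0$ on the disc $|w|\le r$, and $\beta_0(w)=(\zeta(w)-z(w))/w$ on the part of each ray with $|w|\le r'$. This function is continuous on a compact set with connected complement, and holomorphic in its interior. By Mergelyan's theorem it can be approximated uniformly by a polynomial $\beta$. Then $\Lambda_{0,\beta}$ is close to the identity on $V\cup\Gamma_0$, and it sends $\Gamma\cap\{|w|\le r'\}$ outside $C$. It also sends every point with $|w|\geq r'$ outside $C$, because it preserves $w$.

Hence $g'=\Psi\circ\Lambda_{0,\beta}\circ g$ maps $bN\setminus\{b_1,\ldots,b_m\}$, as well as a punctured neighborhood of each $b_i$, into $X\setminus L'$. To obtain $N'$, push the boundary of $N$ slightly inward within these neighborhoods, so that $b_i\notin N'$.
\end{proof}

Together the two lemmas extend an embedding to any larger domain, whatever its topology.

\begin{proposition}
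\label{prop:extend}
Let $M\subset\mathring N$ be domains in $S$, let $L\subset X$ be compact and $\cO(X)$-convex, and let $f\colon M\hra X$ be a holomorphic embedding with $f(bM)\cap L=\emptyset$. Let $L'\subset X$ be compact. Then there are a domain $N'$, which differs from $N$ only in an arbitrarily small neighborhood of $bN$, and a holomorphic embedding $f'\colon N'\hra X$ which approximates $f$ on $M$ as well as desired and satisfies
\[
  f'(N'\setminus\mathring M)\cap L=\emptyset,\qquad f'(bN')\cap L'=\emptyset .
\]
\end{proposition}

\begin{proof}
We first enclose $L$ and the image of $M$ in a holomorphically convex set which misses the image of a slightly larger boundary. Choose domains $M\subset\mathring M_1$, $M_1\subset\mathring M_2$, $M_2\subset\mathring N$, each obtained from the previous one by adding a thin collar. We may assume that $f$ embeds $M_1$ and $f(M_1\setminus\mathring M)\cap L=\emptyset$. Let $\mathbb B\subset\C^3$ be a closed ball containing $L\cup f(M)$ in its interior.

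By (C) and general position, we can approximate $f$ on $M_1$ by a generic map $g\colon M_2\to X$ with the following properties:
\begin{itemize}
\item $g$ embeds $M_1$, $g(M)\subset\mathbb B$, and $g(M_2\setminus\mathring M)\cap L=\emptyset$;
\item no point of $bM$ belongs to a double pair;
\item each of the annuli forming $\mathring M_2\setminus M$ contains a point which is mapped outside $\mathbb B$.
\end{itemize}
Let $W_0$ be the polynomial hull of $L\cup g(bM)$. It lies in $X\cap\mathbb B$ and contains $g(M)$. The annuli are mapped into the complement of $L\cup g(bM)$, so by (A) the set $g^{-1}(W_0)$ meets each of them in an analytic subset. This subset is proper by the third property, hence discrete. We can therefore choose a domain $M_3\subset M_1$, obtained by adding a collar to $M$, such that $g(bM_3)\cap W_0=\emptyset$. Let $W$ be a compact $\cO(X)$-convex neighborhood of $W_0$ which still misses $g(bM_3)$.

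Choose a domain $N_1$ containing $N$ in its interior. Applying (C) with $W$, and then general position, we approximate $g$ on $M_3$ by a generic map $g_1\colon N_1\to X$ which embeds $M_3$ and sends $N_1\setminus\mathring M_3$ outside $W$. Every double pair of $g_1$ has a point outside $M_3$, so no double value lies in $W$. If the approximation is close, then
\begin{equation}
\label{eq:three}
  g_1(M)\subset\mathring W,\qquad g_1(N_1\setminus\mathring M)\cap L=\emptyset,\qquad g_1(bN)\cap W=\emptyset .
\end{equation}
On each boundary curve of $N$ pick a point $b_i$ which belongs to no double pair. Lemma \ref{lem:main}, applied on $N_1$, gives an embedding $g_2\colon N_1\hra X$ which is $\epsilon$-close to $g_1$ over $W$. Since $L\subset W$, for small $\epsilon$ it approximates $g_1$ on $M$ and also satisfies \eqref{eq:three}. By part (b) of that lemma, we may apply Lemma \ref{lem:push} to $g_2$ and $N$. This gives $N'$ and an embedding $f'$ with $f'(bN')\cap L'=\emptyset$. As $f'$ is arbitrarily close to $g_2$ over $W$, the other conclusions follow from \eqref{eq:three} for $g_2$.
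\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:main2}}
\label{sec:proof}
Theorem \ref{th:main} is the case $K=S'=L=\emptyset$ of Theorem \ref{th:main2}, so we prove the latter. The assertion about homotopy is automatic. If $Q$ is a single point, then $X_Q\cong\C^2$ is the complement of a complex curve in $X$, so $X$ is simply connected. Since $S$ is homotopy equivalent to a graph, any two maps $S\to X$ are homotopic.

Choose a domain $M_0$ containing $K$ in its interior, so close to $K$ that $f$ embeds $M_0$ and $S'\cap M_0=S'\cap K$. (If $K$ is empty, take a small disc disjoint from $S'$ and redefine $f$ there to be an embedding which misses $L$.) Put $f_0=f|_{M_0}$ and $L_0=L$. Choose $0<\epsilon_0<\epsilon/2$ so small that every map within $2\epsilon_0$ of $f_0$ on $M_0$ sends $M_0\setminus\mathring K$ outside $L$.

We shall construct increasing sequences of domains $M_j$ exhausting $S$ and of compact $\cO(X)$-convex sets $L_j$ exhausting $X$, together with holomorphic embeddings $f_j\colon M_j\hra X$ and numbers $\epsilon_j>0$. They will satisfy the following conditions, of which (c)--(e) apply for $j\ge1$:
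\begin{itemize}
\item[(a)] $f_j=f$ on $S'\cap M_j$;
\item[(b)] $f_j(bM_j)$ and $f(S'\setminus\mathring M_j)$ are disjoint from $L_j$;
\item[(c)] $M_{j-1}\subset\mathring M_j$, and $|f_j-f_{j-1}|<\epsilon_{j-1}$ on $M_{j-1}$;
\item[(d)] $f_j(M_j\setminus\mathring M_{j-1})\cap L_{j-1}=\emptyset$;
\item[(e)] $\epsilon_j<\epsilon_{j-1}/2$, and every holomorphic map $S\to X$ within $2\epsilon_j$ of $f_j$ on $M_j$ embeds $M_{j-1}$ and sends $M_j\setminus\mathring M_{j-1}$ outside $L_{j-1}$.
\end{itemize}
Conditions (a) and (b) hold for $j=0$. Suppose that stage $j$ is complete.

Let $L_{j+1}$ be the intersection of $X$ with a closed ball, centered at the origin and of radius greater than $j$, whose interior contains $L_j\cup f_j(M_j)$. Since $f|_{S'}$ is proper, only finitely many points of $S'$ are mapped to $L_{j+1}$. Choose a domain $N$ whose interior contains these points, the domain $M_j$, and the $j$th member of a fixed compact exhaustion of $S$. We also require that $bN\cap S'=\emptyset$, and we put $T=S'\cap N$. Let $L'$ be a compact neighborhood of $L_{j+1}$. By (b) there is a compact $\cO(X)$-convex neighborhood $L_j^+$ of $L_j$ which misses $f_j(bM_j)$ and the closed set $f(S'\setminus\mathring M_j)$.

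Apply Lemma \ref{lem:move}(i) to the distinct points $f(s)$, $s\in T$. It gives a number $0<\delta<\epsilon_j/2$ with the following property. Whenever points $e_s\in X$ satisfy $|e_s-f(s)|<\delta$ for $s\in T$, there is an automorphism $\Phi$ of $X$ such that
\begin{equation}
\label{eq:Phi}
\begin{gathered}
  \Phi(e_s)=f(s)\quad (s\in T),\qquad |\Phi-\mathrm{Id}|<\epsilon_j/2\ \text{ on }L_{j+1},\\
  \Phi^{-1}(L_j)\subset L_j^+,\qquad \Phi^{-1}(L_{j+1})\subset L'.
\end{gathered}
\end{equation}

After an arbitrarily small perturbation of $f_j$, its image misses the finite set $f(T\setminus M_j)$. Let $M\subset\mathring N$ be the union of $M_j$ and small disjoint closed discs around the points of $T\setminus M_j$. Extend the perturbed map to an embedding of $M$ by sending the disc around $s$ to a small embedded disc in $X\setminus L_j^+$, with $s\mapsto f(s)$.

Apply Proposition \ref{prop:extend} to this embedding and the sets $M$, $N$, $L_j^+$, $L'$. We obtain a domain $M_{j+1}$ which differs from $N$ only near $bN$, so that $S'\cap M_{j+1}=T\subset\mathring M_{j+1}$. We also obtain an embedding $f'\colon M_{j+1}\hra X$ with
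\[
  f'(M_{j+1}\setminus\mathring M_j)\cap L_j^+=\emptyset,\qquad f'(bM_{j+1})\cap L'=\emptyset .
\]
(On the added discs, the first condition holds by approximation.) If the approximations are close enough, then $f'(M_j)\subset L_{j+1}$, $|f'-f_j|<\delta$ on $M_j$, and $|f'-f|<\delta$ on $T$. Take $\Phi$ as in \eqref{eq:Phi} for $e_s=f'(s)$, and set $f_{j+1}=\Phi\circ f'$. Then (a)--(d) hold for $j+1$. By (d) and the Cauchy estimates, (e) holds for all sufficiently small $\epsilon_{j+1}$. This completes the induction.

\smallskip
\noindent{\em Conclusion of the proof.} By (c) and (e), the sequence $f_j$ converges uniformly on compacts to a holomorphic map $F\colon S\to X$, and $|F-f_j|<2\epsilon_j$ on $M_j$. In particular, $|F-f|<\epsilon$ on $K$. By (a) we have $F=f$ on $S'$. Condition (e) shows that $F$ is an injective immersion and that $F(S\setminus\mathring M_j)\cap L_j=\emptyset$ for every $j$. Hence $F$ is proper. The case $j=0$, together with the choice of $\epsilon_0$, gives $F(S\setminus\mathring K)\cap L=\emptyset$. \qed

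\begin{remark}
\label{rem:limits}
Every compact subset of $X$ lies in some $X_Q$. So Theorem \ref{th:main} implies that every compact bordered Riemann surface embeds holomorphically into an affine algebraic surface $xw=q(z)$, whose degree may depend on the Riemann surface.

Affine density is used only in Step 4 of Lemma \ref{lem:main}. There we need one unused zero of $p$ for each point where the curve meets $H$, and we have no control over the number or the configuration of these points. For this reason the proof does not cover $xy=\sin z$, nor any polynomial $p$, and in particular not $\C^2$. It does show that an open Riemann surface which fails to embed properly into $\C^2$, if one exists, still embeds into a simply connected Stein surface with the density property which is a deformation of $\C^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} A.~Alarc\'on and F.~J.~L\'opez, {\em Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\C^2$}, J. Geom. Anal. {\bf 23} (2013), 1794--1805.

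\bibitem{AFRW} R.~Andrist, F.~Forstneri\v c, T.~Ritter and E.~F.~Wold, {\em Proper holomorphic embeddings into Stein manifolds with the density property}, J. Anal. Math. {\bf 130} (2016), 135--150; arXiv:1309.6956.

\bibitem{AW} R.~Andrist and E.~F.~Wold, {\em Riemann surfaces in Stein manifolds with the density property}, Ann. Inst. Fourier {\bf 64} (2014), 681--697.

\bibitem{BN} S.~R.~Bell and R.~Narasimhan, {\em Proper holomorphic mappings of complex spaces}, in: Several Complex Variables VI, Encyclopaedia Math. Sci. 69, Springer, 1990, 1--38.

\bibitem{EG} Y.~Eliashberg and M.~Gromov, {\em Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$}, Ann. of Math. {\bf 136} (1992), 123--135.

\bibitem{Fo} O.~Forster, {\em Plongements des vari\'et\'es de Stein}, Comment. Math. Helv. {\bf 45} (1970), 170--184.

\bibitem{F2017} F.~Forstneri\v c, {\em Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.

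\bibitem{F2019} F.~Forstneri\v c, {\em Proper holomorphic immersions into Stein manifolds with the density property}, J. Anal. Math. {\bf 139} (2019), 585--596.

\bibitem{F2023} F.~Forstneri\v c, {\em Recent developments on Oka manifolds}, Indag. Math. {\bf 34} (2023), 367--417.

\bibitem{FK} F.~Forstneri\v c and F.~Kutzschebauch, {\em The first thirty years of Anders\'en--Lempert theory}, Anal. Math. {\bf 48} (2022), 489--544; arXiv:2111.08802.

\bibitem{FR} F.~Forstneri\v c and J.-P.~Rosay, {\em Approximation of biholomorphic mappings by automorphisms of $\C^n$}, Invent. Math. {\bf 112} (1993), 323--349.

\bibitem{FW2009} F.~Forstneri\v c and E.~F.~Wold, {\em Bordered Riemann surfaces in $\C^2$}, J. Math. Pures Appl. {\bf 91} (2009), 100--114.

\bibitem{FW2013} F.~Forstneri\v c and E.~F.~Wold, {\em Embeddings of infinitely connected planar domains into $\C^2$}, Anal. PDE {\bf 6} (2013), 499--514.

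\bibitem{GS} J.~Globevnik and B.~Stens\o nes, {\em Holomorphic embeddings of planar domains into $\C^2$}, Math. Ann. {\bf 303} (1995), 579--597.

\bibitem{KK} S.~Kaliman and F.~Kutzschebauch, {\em Density property for hypersurfaces $UV=P(\bar X)$}, Math. Z. {\bf 258} (2008), 115--131.

\bibitem{KZ} S.~Kaliman and M.~Zaidenberg, {\em Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups {\bf 4} (1999), 53--95.

\bibitem{Ku} Y.~Kusakabe, {\em Oka properties of complements of holomorphically convex sets}, Ann. of Math. {\bf 199} (2024), 899--917.

\bibitem{KL} F.~Kutzschebauch and A.~Lind, {\em Holomorphic automorphisms of Danielewski surfaces I: density of the group of overshears}, Proc. Amer. Math. Soc. {\bf 139} (2011), 3915--3927.

\bibitem{R} T.~Ritter, {\em A strong Oka principle for embeddings of some planar domains into $\C\times\C^*$}, J. Geom. Anal. {\bf 23} (2013), 571--597.

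\bibitem{S} J.~Sch\"urmann, {\em Embeddings of Stein spaces into affine spaces of minimal dimension}, Math. Ann. {\bf 307} (1997), 381--399.

\bibitem{St} G.~Stolzenberg, {\em Uniform approximation on smooth curves}, Acta Math. {\bf 115} (1966), 185--198.

\bibitem{V2001} D.~Varolin, {\em The density property for complex manifolds and geometric structures}, J. Geom. Anal. {\bf 11} (2001), 135--160.

\bibitem{W1} E.~F.~Wold, {\em Proper holomorphic embeddings of finitely and some infinitely connected subsets of $\C$ into $\C^2$}, Math. Z. {\bf 252} (2006), 1--9.

\bibitem{W2} E.~F.~Wold, {\em Embedding Riemann surfaces properly into $\C^2$}, Internat. J. Math. {\bf 17} (2006), 963--974.

\end{thebibliography}
\end{document}
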